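\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf C}\newcommand{\D}{\mathbf D}\newcommand{\E}{\mathbf E}
\newcommand{\h}{\mathbf H}\newcommand{\p}{\mathbf P}\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}
\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}\newcommand{\CZ}{\mathcal Z}
\newcommand{\SLE}{{\rm SLE}}\newcommand{\CLE}{{\rm CLE}}
\newcommand{\Mod}{\operatorname{Mod}}\newcommand{\diam}{\operatorname{diam}}
\newcommand{\one}{{\bf 1}}\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}

\begin{document}

\title[Removability and connectivity for non-simple SLE]{A non-simple SLE is conformally removable if and only if its adjacency graph is connected}
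\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CK$ be the set of $\kappa\in(4,8)$ for which the adjacency graph of the complementary components of an $\SLE_\kappa$ is a.s.\ connected. Kavvadias, Miller and Schoug proved that $\SLE_\kappa$ is conformally removable for $\kappa\in\CK$. We show that their hypothesis is also necessary: for every $\kappa\in(4,8)\setminus\CK$, the curve is a.s.\ not removable. Non-removability was previously known only for $\kappa$ close to $8$. The main step is to prove that the paths which cross the curve countably often and join different components of the graph have zero modulus. We combine this with a recent characterization of removable sets due to Ntalampekos, which builds on work of OpenAI. We also enlarge the explicit range of removability from $\kappa\le5.6158\ldots$ to $\kappa\le\kappa_*\approx5.669$.
\end{abstract}

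\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A compact set $E\subseteq\C$ is \emph{conformally removable} if the only homeomorphisms of $\C$ that are conformal off $E$ are affine. The question of whether the Schramm--Loewner evolution ($\SLE_\kappa$) has this property comes from Liouville quantum gravity. There the curve appears as the interface of a conformal welding \cite{She16,DMS}, and removability makes the welding unique.

For $\kappa<4$ the curve is removable by \cite{JS,RS}, and for $\kappa=4$ by \cite{KMS22}. For $\kappa\ge8$ it has positive area and is not removable. From now on $\kappa\in(4,8)$ and $\eta$ is an $\SLE_\kappa$ in $\h$ from $0$ to $\infty$. The components of $\h\setminus\eta$ are called \emph{bubbles}. Joining two bubbles by an edge when their boundaries meet defines the \emph{adjacency graph}. Let $\CK$ be the set of $\kappa\in(4,8)$ for which this graph is a.s.\ connected.

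Three results are known in this regime. Kavvadias, Miller and Schoug \cite{KMS23} proved that $\eta$ is a.s.\ removable if $\kappa\in\CK$. Gwynne and Pfeffer \cite{GP} proved that $(4,\kappa_0]\subseteq\CK$, where $\kappa_0\approx5.6158$. Liu and Zhuang \cite{LZ} proved that for $\kappa$ sufficiently close to $8$ the range of $\eta$ contains a Sierpi\'nski carpet. It is then not removable by \cite{Nta21}, and $\kappa\notin\CK$. These results leave open the possibility of a phase in which the graph is disconnected and the curve is nevertheless removable. We show that there is no such phase.

\begin{theorem}\label{thm:main}
Let $\kappa\in(4,8)$. If $\kappa\notin\CK$, then a.s.\ the following hold.
\begin{enumerate}[(i)]
\item For all $0\le s<t$, the set $\eta([s,t])\cap\h$ contains a compact set which is not removable for continuous $W^{1,2}$ functions.
\item These compact sets are not conformally removable. In particular, some homeomorphism $\h\to\h$ is conformal on $\h\setminus\eta$ but not on $\h$.
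\end{enumerate}
Together with \cite[Theorem~1.1]{KMS23}, this shows that $\SLE_\kappa$ is a.s.\ conformally removable if $\kappa\in\CK$, and a.s.\ not conformally removable otherwise.
\end{theorem}

Our second result gives new values of $\kappa$ for which the curve is removable.

\begin{theorem}\label{thm:range}
The equation $\kappa\cot(\pi\kappa/4)+2\cot(4\pi/\kappa)=0$ has a unique solution $\kappa_*$ in $(4,8)$, and $5.668<\kappa_*<5.670$. We have $(4,\kappa_*]\subseteq\CK$. Hence $\SLE_\kappa$ is a.s.\ conformally removable for $\kappa\in(4,\kappa_*]$.
\end{theorem}

Some remarks on these statements are in order.
\begin{itemize}
\item Theorem~\ref{thm:main} holds for every $\kappa\notin\CK$, including the points of $\partial\CK$ outside $\CK$. The proof is not perturbative and does not construct a carpet.
\item Both parts of Theorem~\ref{thm:main} use the preprint \cite{Nta26}, as stated in Theorem~\ref{thm:cned} below. The passage from (i) to (ii) uses the part of \cite{Nta26} that rests on a theorem announced by OpenAI \cite{OAI}. Nothing else in this paper depends on \cite{OAI}.
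\item The path of bubbles behind Theorem~\ref{thm:range} is that of \cite{GP}, where its growth rate is bounded from below. We compute the growth rate exactly.
\item We do not determine $\CK$. In particular, we do not know whether $\CK$ is an interval or whether $6\in\CK$.
\end{itemize}

By \cite{Nta26}, a removable set can be crossed by many paths, in the sense of modulus, which meet it in a countable set. Connectivity of the adjacency graph asks for paths that meet $\eta$ in a finite set. The difference is that two infinite chains of bubbles, from different components of the graph, might converge to a common point. The following theorem says that such points are invisible to modulus.

\begin{theorem}\label{thm:modulus}
Let $\kappa\in(4,8)$. Consider the paths in $\h$ which meet $\eta$ in a countable set and whose endpoints lie in bubbles from different components of the adjacency graph. Almost surely, this family has modulus zero.
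\end{theorem}

Let us describe the proof. Suppose that a path $\gamma$ passes from the component of a point $u$ to the component of a point $v$ at a point $x$. We resample the curve in a ball of radius of order $\delta$ near $x$. At a positive fraction of scales $\delta$, this connects $u$ to $v$ with probability bounded from below. In the new configuration the ball is pivotal for the connection, and every other pivotal ball lies along $\gamma$. If there are $k$ pivotal balls, they carry a density which gives $\gamma$ length at least $1$ and has energy $O(1/k)$. The resampling could have taken place at any of the $k$ balls, and this factor of $k$ cancels the $1/k$. The total energy is therefore at most a constant times the probability that a pivotal ball of size $\delta$ exists, and this tends to $0$ with $\delta$.

Comparing configurations by a local modification is a classical device in percolation \cite{AKN,BK}. The tools which make it available here are due to Ambrosio, Miller and Yuan \cite{AMY}. Countable crossings were introduced into the study of removability by Ntalampekos; see \cite{Nta24}.

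\subsection*{Outline}
Section~\ref{sec:prelim} states the results that we use. In Section~\ref{sec:resampling} we construct the resampling and show that it works at many scales near every point. Section~\ref{sec:paths} contains the proofs of Theorems~\ref{thm:modulus} and~\ref{thm:main}. Section~\ref{sec:range}, which is independent of Sections~\ref{sec:resampling} and~\ref{sec:paths}, contains the proof of Theorem~\ref{thm:range}.

\subsection*{Notation}
We write $\D$ for the unit disk, $\delta_j=2^{-j}$, $\CZ_j=(\delta_j/2)\Z^2$ and $B_{z,j}=\ol B(z,3\delta_j)$. Curves are often identified with their ranges. Finite sets are countable. A disk is \emph{rational} if its center and radius are.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schramm--Loewner evolution}

The curve $\eta$ is continuous and transient \cite{RS}. A time $s$ is a \emph{cut time} of a curve if the set of points visited before $s$, the point visited at $s$, and the set of points visited after $s$ are pairwise disjoint. We need two facts.

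\begin{enumerate}
\item[(S1)] Almost surely, $\eta$ has uncountably many cut times in every interval $(0,t)$, and $\eta(s)\in\h$ for every cut time $s>0$.
\item[(S2)] If $K\subseteq\R\setminus\{0\}$ is compact, then $\p[\eta\cap K=\emptyset]>0$.
\end{enumerate}

Fact (S1) follows from \cite[Theorem~1.2]{MW}, scaling, and \cite[Section~2.2]{GP}. For (S2), ask that the driving function stay very close to $0$ up to a large time $T$. Then $K$ has not been hit by time $T$. Its image under the centered Loewner map lies in two intervals of bounded length at distance of order $\sqrt T$ from $0$. These are unlikely to be hit, by scaling and because $\eta$ a.s.\ avoids $\pm1$.

\subsection{Conformal loop ensembles}

All $\CLE_\kappa$ in this paper are nested. Their loops are continuous, and in $\D$ only finitely many have diameter above any given positive number \cite{She09,MS17}.

A \emph{marked domain} is a simply connected domain with $2N\ge0$ distinct marked prime ends. A \emph{link pattern} is a planar pairing of the marked points. A \emph{multichordal $\SLE_\kappa$} with a given link pattern is a family of $N$ chords joining the paired points, with the following property: given the other chords, each chord is an $\SLE_\kappa$ in the component of their complement that has its endpoints on the boundary.

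A \emph{multichordal $\CLE_\kappa$} is defined in \cite{AMY} for each marked domain with an exterior link pattern. It consists of $N$ chords and a $\CLE_\kappa$ in each complementary component. Given the interior link pattern that they form, the chords are a multichordal $\SLE_\kappa$. The case $N=0$ is the usual $\CLE_\kappa$.

Let $\Gamma$ be a multichordal $\CLE_\kappa$, and let $U\Subset V$ be disks compactly contained in its domain. The \emph{partial exploration} for $(U,V)$ reveals all maximal segments of loops and chords which meet the complement of $V$ and avoid $U$. It leaves an unexplored domain between $U$ and $V$, marked by the loose ends of the revealed segments. We write $D_{z,j}$ for this marked domain when $U=B(z,2\delta_j)$ and $V=B(z,3\delta_j)$. Its boundary is locally connected, because the revealed segments which enter $V$ are curves attached to $\C\setminus V$ whose diameters tend to $0$.

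The following results are from \cite{AMY}.

\begin{enumerate}
\item[(C1)] For each link pattern, multichordal $\SLE_\kappa$ exists, is unique and is conformally invariant. It is also Markov: if a chord is run from one of its ends up to a stopping time, what remains is a multichordal $\SLE_\kappa$ in the remaining marked domain.
\item[(C2)] Given a partial exploration, the unexplored part of $\Gamma$ is a multichordal $\CLE_\kappa$ in the unexplored marked domain, with the induced exterior link pattern.
\item[(C3)] Suppose that a sequence of marked domains with the same exterior link pattern converges in the Carath\'eodory sense to a marked domain which compactly contains $V$. Then the law of the part left unexplored by the exploration for $(U,V)$ converges in total variation. In particular, so does the law of the segments of loops and chords lying in $U$.
\item[(C4)] Let $\Gamma$ be a $\CLE_\kappa$ in $\D$. Say that $(z,j)$ is \emph{$s$-separated} if the marked points of $D_{z,j}$ are at distance at least $s\delta_j$ from each other. For every $b>1$ there are $s,c>0$ with the following property. If $B(z,4\delta_{j_0})\subseteq\D$ and $k\ge1$, then with probability at least $1-ce^{-bk}$, the pair $(z,j)$ is $s$-separated for at least $9k/10$ of the scales $j_0<j\le j_0+k$.
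\end{enumerate}

For (C1) and (C2) see \cite[Section~1.2]{AMY}. Statement (C3) is also recalled in \cite[Section~2]{MY25a}. Statement (C4) is \cite[Lemma~4.4]{AMY} in the form recalled in \cite{MY25b}.

\subsection{Modulus and removability}

The modulus of a family of paths is the infimum of $\int\rho^2$ over Borel functions $\rho\ge0$ such that $\int_\gamma\rho\,ds\ge1$ for each rectifiable path $\gamma$ in the family. It is conformally invariant and countably subadditive. It vanishes if and only if some $\rho\in L^2$ has infinite integral along all of these paths.

Let $\Delta(F,G)$ be the family of paths joining $F$ to $G$. A compact set $E$ is \emph{countably negligible for extremal distances} (CNED) if, for all disjoint non-degenerate continua $F,G$, the paths in $\Delta(F,G)$ which meet $E$ in a countable set have modulus $\Mod\Delta(F,G)$. It is \emph{removable for continuous $W^{1,2}$ functions} if every continuous function on $\C$ which belongs to $W^{1,2}(\C\setminus E)$ belongs to $W^{1,2}(\C)$. Multiplying by a cutoff shows that the latter property is preserved by conformal maps defined near $E$.

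\begin{theorem}[{\cite[Theorems~1.1 and~1.5]{Nta26}}]\label{thm:cned}
Let $E\subseteq\C$ be compact.
\begin{enumerate}[(i)]
\item $E$ is CNED if and only if it is removable for continuous $W^{1,2}$ functions.
\item $E$ is CNED if and only if it is conformally removable.
\end{enumerate}
\end{theorem}

The proof of (ii) in \cite{Nta26} uses \cite[Theorem~5.1]{OAI}. The proof of (i) does not.

\section{Resampling near a point}\label{sec:resampling}

In this section we resample a $\CLE_\kappa$ inside $B_{z,j}$ in such a way that all paths arriving from outside can be joined to each other. A path may arrive arbitrarily close to a marked point of $D_{z,j}$. To deal with this, we keep an initial segment of each chord and use the cut points of that segment.

\subsection{Construction of the resampling}

Let $\psi\colon\D\to D_{z,j}$ be conformal with $\psi(0)=z$ and $\psi'(0)>0$. It extends continuously to $\ol\D$. By the Schwarz lemma,
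\begin{equation}\label{eq:schwarz}
B(z,\delta_j)\subseteq\psi(B(0,1/2)).
\end{equation}
Let $x_1,\dots,x_{2N}\in\partial\D$ correspond to the marked points, listed by argument. Let $\eta_i$ be the preimage of the unexplored chord starting from the $i$th marked point, so that each chord is listed twice. Put $\epsilon=\frac14\wedge\frac13\min_{i\ne k}|x_i-x_k|$.

For each $N$, fix a list of the $2N$-tuples of closed rational disks in which every tuple occurs infinitely often. Let $m\ge1$ and let $(A_1,\dots,A_{2N})$ be the $m$th tuple. Let $\sigma_i$ be the first time that $\eta_i$ hits $A_i\cup\partial B(x_i,\epsilon)$. The \emph{initial segments} $\eta_i([0,\sigma_i])$ are pairwise disjoint and avoid $B(0,3/4)$. Let $\D'$ be the component of their complement in $\D$ that contains $0$, marked by their tips. Condition on the partial exploration, the interior link pattern and the initial segments. By (C2) and $2N$ applications of (C1), the remaining \emph{middle parts} of the chords form a multichordal $\SLE_\kappa$ in $\D'$.

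We define $\Gamma^{z,j,m}$ by keeping the data on which we just conditioned, and resampling everything else from its conditional law. Then $\Gamma^{z,j,m}$ has the same law as $\Gamma$. Since the link pattern is kept, each loop $\CL$ of $\Gamma$ not contained in $B_{z,j}$ corresponds to a loop $\CL'$ of $\Gamma^{z,j,m}$, and
\begin{equation}\label{eq:local}
\CL'\setminus B_{z,j}=\CL\setminus B_{z,j}.
\end{equation}

A \emph{pin} of the $i$th initial segment is a cut time $s\in(0,\sigma_i)$ of $\eta_i|_{[0,\sigma_i]}$ such that $\eta_i([s,\sigma_i])\subseteq\D$. Suppose that every initial segment has uncountably many pins. We then choose, as a measurable function of the segment, a pin $t_i$ which is preceded by uncountably many pins, and we set
\[
p_i=\eta_i(t_i),\qquad \Lambda=\partial\D\cup\bigcup_i\eta_i([0,t_i]).
\]
In this case the resampling is \emph{successful} if the new middle parts avoid $\Lambda$. Let $q_m$ be the minimum, over all link patterns, of the probability that a multichordal $\SLE_\kappa$ in $\D'$ avoids $\Lambda$. If some initial segment has only countably many pins, let $q_m=0$. Given $\Gamma$, the resampling is successful with probability at least $q_m$. Finally, set
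\[
M(z,j)=\inf\{m:q_m\ge1/m\},
\]
with $M(z,j)=1$ if $N=0$. This definition is invariant under translation and scaling.

\begin{lemma}\label{lem:finite}
For a multichordal $\CLE_\kappa$ in any marked domain containing $B_{z,j}$, we a.s.\ have $M(z,j)<\infty$.
\end{lemma}

\begin{proof}
Every tuple is listed infinitely often, so it suffices to find $m$ with $q_m>0$.

Given the other chords, $\eta_i$ is an $\SLE_\kappa$ in a subdomain of $\D$. By (S1), before it reaches $\partial B(x_i,\epsilon)$ there is a time interval $(a,b)$ which contains uncountably many cut times and during which $\eta_i$ stays in this open subdomain. Choose a cut time $t\in(a,b)$ with uncountably many cut times in $(a,t)$. Let $A_i$ be a closed rational disk which meets $\eta_i((t,b))$ and is disjoint from $\eta_i([0,t])$. Then $\sigma_i\in(t,b)$, and all cut times in $(a,t]$ are pins. So for some $m$, every initial segment has uncountably many pins.

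Now fix any link pattern and take a multichordal $\SLE_\kappa$ in $\D'$. Resample its $N$ curves one after another, each given the others. This preserves the law. At each step the new curve is an $\SLE_\kappa$ in a subdomain of $\D\setminus\Lambda$ with locally connected boundary, and its endpoints are not in the compact set $\Lambda$. By (S2) it avoids $\Lambda$ with positive conditional probability. Hence with positive probability all $N$ curves avoid $\Lambda$ after the last step, and $q_m>0$.
\end{proof}

The next lemma records what a successful resampling achieves.

\begin{lemma}\label{lem:success}
Suppose that $N\ge1$ and that the resampling is successful. Then there are a domain $\Omega$ with $B(z,\delta_j)\subseteq\Omega\subseteq B_{z,j}$ and a finite set $P\subseteq B_{z,j}$ such that the following hold for each loop $\CL$ not contained in $B_{z,j}$.
\begin{enumerate}[(i)]
\item $\CL'\setminus\Omega\subseteq\CL$.
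\item For every countable set $S$, any two points of $\partial\Omega\setminus(S\cup P)$ are joined by a path in $\ol\Omega\setminus S$ which meets $\CL'$ in a finite set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_0$ be the component of $\D\setminus\Lambda$ containing $0$. Put $\Omega=\psi(\Omega_0)$ and $P=\{\psi(p_i):1\le i\le2N\}$. The inclusions for $\Omega$ follow from \eqref{eq:schwarz}. Let $X\subseteq\D$ be the union of the parts of the new chords between the times $t_i$ at their two ends. It is compact, and it lies in $\Omega_0$ apart from the points $p_i$. The new middle parts lie in $\Omega_0$, which gives (i). We also have $\CL'\cap\Omega\subseteq\psi(X)$.

Let $f\colon\D\to\Omega_0$ be conformal, extended continuously to $\ol\D$. Each $p_i$ has exactly one preimage $\zeta_i\in\partial\D$. Indeed, two preimages would give a Jordan curve in $\Omega_0\cup\{p_i\}$ with points of $\Lambda$ on both sides, whereas $\Lambda\setminus\{p_i\}$ is connected. The $\zeta_i$ divide $\partial\D$ into $2N$ open arcs, and the compact set $f^{-1}(X)$ is disjoint from these arcs. Any two points of the same arc can therefore be joined through $\D\setminus f^{-1}(X)$ while avoiding a given countable subset of $\D$.

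Let $s<t_i$ be a pin. The point $\eta_i(s)$ separates $p_i$ in $\Lambda$ from all the other $p_k$. The image under $f$ of either closed arc adjacent to $\zeta_i$ is a path in $\Lambda$ from $p_i$ to another $p_k$. So both of these arcs contain a preimage of $\eta_i(s)$. As there are uncountably many such pins, we can choose one with $\psi(\eta_i(s))\notin S$.

The two given points are images under $\psi\circ f$ of points of the open arcs. We join them by moving along an arc inside $\D\setminus f^{-1}(X)$, passing to the next arc through a pin, and so on. The resulting path can be chosen to avoid $S$, and it lies in $\Omega\setminus\psi(X)$ apart from finitely many points.
\end{proof}

\subsection{Good scales}

From now on $\Gamma$ is a $\CLE_\kappa$ in $\D$.

\begin{proposition}\label{prop:scales}
There is a constant $m_0$ such that for each compact $K\subseteq\D$ the following a.s.\ holds for all large $n$. For every $x\in K$, at least $n/2$ of the scales $n<j\le2n$ admit a point $z\in\CZ_j$ with $|z-x|<\delta_j$ and $M(z,j)\le m_0$.
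\end{proposition}

\begin{proof}
Let $s$ be as in (C4) with $b=4$. Fix $y\in\D$, and consider only scales $j$ with $B(y,16\delta_j)\subseteq\D$. Let $z_j$ be a point of $\CZ_j$ closest to $y$, so that $|z_j-y|<\delta_j/2$. Let $\CG_j$ be the $\sigma$-algebra generated by the partial exploration which defines $D_{y,j}$. These $\sigma$-algebras increase with $j$.

\emph{Step 1. One scale.} We claim that for each $p>0$ there is $m_0$, independent of $y$ and $j$, such that
\begin{equation}\label{eq:onescale}
\p[M(z_j,j)>m_0\mid\CG_{j-2}]\le p\quad\text{on the event that $(y,j-2)$ is $s$-separated.}
\end{equation}
After applying $w\mapsto(w-z_j)/\delta_j$, the domain $D_{y,j-2}$ lies between $B(0,7)$ and $B(0,13)$. Its marked points lie on the boundary of a disk of radius $8$ contained in it, at distance at least $4s$ from each other, so their number is bounded. The boundary arc between two consecutive marked points has harmonic measure from $0$ bounded below in terms of $s$. Indeed, a Brownian motion has probability bounded below to leave that disk between the two points and then reach $\partial B(0,14)$ without crossing the radii that lead to them. These marked domains therefore lie in a sequentially compact family for Carath\'eodory convergence.

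The value $M(z_j,j)$ is a function of the segments of loops in $B(z_j,4\delta_j)$. By (C2) and (C3), its conditional laws lie in a family of laws which is compact in total variation. By Lemma~\ref{lem:finite}, each of these laws is carried by finite values. The family is therefore tight, which is \eqref{eq:onescale}.

\emph{Step 2. Many scales.} The variable $M(z_j,j)$ is determined by $D_{z_j,j}$ and the initial segments, and not by the link pattern. By \eqref{eq:schwarz} these segments avoid $B(z_j,\delta_j)$, which contains $B(y,3\delta_{j+3})$. Hence $M(z_j,j)$ is $\CG_{j+3}$-measurable.

Call $j$ \emph{bad} if $(y,j-2)$ is $s$-separated and $M(z_j,j)>m_0$. By \eqref{eq:onescale}, any $k$ given scales in the same residue class modulo $5$ are all bad with probability at most $p^k$. So the probability that at least $n/4$ of the scales $n<j\le2n$ are bad is at most $2^np^{n/20}$. We choose $p$ so that this is at most $e^{-4n}$. Together with (C4), this shows that outside an event of probability $O(e^{-4n})$ we have $M(z_j,j)\le m_0$ for at least $n/2$ of these scales.

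Now take a union bound over the $O(16^n)$ points $y\in\CZ_{2n}$ within distance $\delta_{2n}/2$ of $K$, and apply the Borel--Cantelli lemma. Each $x\in K$ is within distance $\delta_{2n}/2$ of such a point $y$, and then $|z_j-x|<\delta_j$ for $j\le2n$.
\end{proof}

\section{Paths with countably many crossings}\label{sec:paths}

\subsection{Linked points}

Throughout this subsection $E\subseteq\C$ is a deterministic closed set. We use a notion of connection that survives the removal of any sufficiently small ball.

\begin{definition}
Let $O$ be open. Points $u,v\in O\setminus E$ are \emph{linked in $O$} if, for every countable set $S\subseteq\C\setminus\{u,v\}$, some path from $u$ to $v$ in $O\setminus S$ meets $E$ in a finite set.
\end{definition}

A disk minus a countable set is path-connected. It follows that being linked in $O$ is an equivalence relation, and that points in the same component of $O\setminus E$ are linked. The relation is increasing in $O$ and depends only on $E\cap O$. It can also be described by finite chains of components of $O\setminus E$ in which consecutive components have uncountably many common accessible boundary points in $O$. This is an analytic condition on $E$, so the events below are universally measurable.

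Fix an open disk $O$, points $u,v\in O$ and $r>0$. Call $z\in\CZ_j$ \emph{pivotal} if $B_{z,j}$ is disjoint from $\ol B(u,r)\cup\ol B(v,r)$, and $u,v$ are linked in $O$ but not in $O\setminus B_{z,j}$. Let $\CC_j(E)$ be the finite set of pivotal points.

\begin{lemma}\label{lem:nopivot}
We have $\CC_j(E)=\emptyset$ for all large $j$.
\end{lemma}

\begin{proof}
Suppose not. Then $u,v$ are linked in $O$, and along a subsequence there are $z_j\in\CC_j(E)$ converging to a point $y\notin\{u,v\}$. Let $S_j$ be a countable set witnessing that $u,v$ are not linked in $O\setminus B_{z_j,j}$. Some path from $u$ to $v$ in $O$ avoids $\{y\}\cup\bigcup_jS_j$ and meets $E$ in a finite set. This path avoids $B_{z_j,j}$ for large $j$, a contradiction.
\end{proof}

Let $\gamma\colon[0,1]\to\C$ be a simple path which meets $E$ in a countable set and has its endpoints outside $E$. A time $t$ is \emph{regular} if, for every open $O'\ni\gamma(t)$, there is a neighborhood $J$ of $t$ such that all points of $\gamma(J)\setminus E$ are linked in $O'$. The times with $\gamma(t)\notin E$ are dense, and they are regular. By compactness we have the following.

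\begin{enumerate}
\item[(R)] If all times in $[a,b]$ are regular and $\gamma(a),\gamma(b)\notin E$, then $\gamma(a)$ and $\gamma(b)$ are linked in every open set containing $\gamma([a,b])$.
\end{enumerate}

We call $\gamma$ a \emph{jump} for $(O,u,v,r)$ if the following hold:
\begin{itemize}
\item $\ol B(u,r)\cup\ol B(v,r)\subseteq O\setminus E$, and $u,v$ are not linked in $O$;
\item $\gamma$ runs in $O$ from $B(u,r)$ to $B(v,r)$ and has exactly one irregular time.
\end{itemize}

\begin{lemma}\label{lem:jump}
If $\gamma$ has an irregular time, then it has a subpath which is a jump for some rational $(O,u,v,r)$. The disk $O$ can be taken arbitrarily small.
\end{lemma}

\begin{proof}
The closure of the set of irregular times lies in $\gamma^{-1}(E)$. It is a nonempty countable compact set, so it has an isolated point $t$, which is itself irregular. Any sufficiently small rational disk $O\ni\gamma(t)$ witnesses that $t$ is irregular. Choose $a<t<b$ such that $\gamma([a,b])\subseteq O$, the points $\gamma(a),\gamma(b)$ are outside $E$, and $t$ is the only irregular time in $[a,b]$.

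By (R), the points of $\gamma([a,t))\setminus E$ are linked in $O$ to $\gamma(a)$, and those of $\gamma((t,b])\setminus E$ to $\gamma(b)$. Hence $\gamma(a)$ and $\gamma(b)$ are not linked in $O$. It remains to choose small rational disks $B(u,r)\ni\gamma(a)$ and $B(v,r)\ni\gamma(b)$.
\end{proof}

\subsection{Jumps have zero modulus}

\begin{proposition}\label{prop:jumps}
Almost surely, the following holds for every loop $\CL$ of $\Gamma$, with $E=\CL$. The simple paths in $\D$ which have their endpoints outside $\CL$, meet $\CL$ in a countable set, and have an irregular time form a family of modulus zero.
\end{proposition}

\begin{proof}
\emph{Step 1. Setup.} Fix $(O,u,v,r)$ with $\ol O\subseteq\D$, and fix $d>0$. Choose $\CL$ uniformly among the finitely many loops with $\diam(\CL\setminus O)\ge d$, and put $\CL=\emptyset$ if there are none. By Lemma~\ref{lem:jump} and countable subadditivity, it suffices to show that the jumps for $(O,u,v,r)$ a.s.\ have modulus zero.

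If $B_{z,j}\subseteq O$, let $\CL^{z,j,m}$ be the loop of $\Gamma^{z,j,m}$ corresponding to $\CL$. By \eqref{eq:local}, the list of loops from which $\CL$ was chosen is determined by the data kept in the resampling. Hence $\CL^{z,j,m}$ has the same law as $\CL$.

\emph{Step 2. A density of small energy.} Let $g_j(E)=0$ if $\CC_j(E)=\emptyset$, and otherwise let
\[
g_j(E)=\frac1{\delta_j\,|\CC_j(E)|}\sum_{w\in\CC_j(E)}\one_{B(w,8\delta_j)}.
\]
These balls have bounded overlap, so $\int g_j(E)^2\le C/|\CC_j(E)|$ for a universal constant $C$. With $m_0$ as in Proposition~\ref{prop:scales}, define $\rho_j\ge0$ by
\[
\rho_j^2=\sum_{m\le m_0}\ \sum_{z\in\CZ_j:\,B_{z,j}\subseteq O}
\E\Big[\one_{\{z\in\CC_j(\CL^{z,j,m})\}}\,g_j(\CL^{z,j,m})^2\ \Big|\ \Gamma,\CL\Big].
\]
By the equality in law from Step 1,
\begin{equation}\label{eq:energy}
\E\int\rho_j^2\le m_0\,\E\Big[|\CC_j(\CL)|\int g_j(\CL)^2\Big]\le Cm_0\,\p[\CC_j(\CL)\ne\emptyset].
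\end{equation}
The right side tends to $0$ as $j\to\infty$ by Lemma~\ref{lem:nopivot}.

\emph{Step 3. Jumps are long at good scales.} Let $\gamma$ be a rectifiable jump with irregular time $t_0$, and put $x=\gamma(t_0)\in\CL$. Suppose that $j$ is large, depending on $\gamma$, and that $z\in\CZ_j$ satisfies $|z-x|<\delta_j$ and $m:=M(z,j)\le m_0$. We claim that
\begin{equation}\label{eq:length}
\int_\gamma\rho_j\,ds\ge1/m_0.
\end{equation}
Since $j$ is large, $B_{z,j}$ lies in $O$ and avoids $\ol B(u,r)\cup\ol B(v,r)$, and $\diam\gamma>16\delta_j$. Since $x\in\CL$, we have $N\ge1$. Write $\CL'=\CL^{z,j,m}$ and suppose that the resampling is successful. We first prove:

\begin{enumerate}
\item[($*$)] For $\CL'$, the points $u,v$ are linked in every open set $O'$ which contains $\gamma\cup B_{z,j}\cup\ol B(u,r)\cup\ol B(v,r)$.
\end{enumerate}

Let $\Omega$ and $P$ be as in Lemma~\ref{lem:success}, and let $S\subseteq\C\setminus\{u,v\}$ be countable. Choose $t<t_0$ with $\gamma(t)\in\Omega\setminus\CL$. By (R), the points $u$ and $\gamma(t)$ are linked in $O'$ for $\CL$. Take a path between them in $O'$ which meets $\CL$ in a finite set and avoids $(S\cup P)\setminus\{\gamma(t)\}$. Stop it when it first hits $\ol\Omega$. The stopped path avoids $S$ and ends in $\partial\Omega\setminus(S\cup P)$. By Lemma~\ref{lem:success}(i) it meets $\CL'$ in a finite set. Construct a second path from $v$ in the same way, and join the two by Lemma~\ref{lem:success}(ii). This proves ($*$).

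Taking $O'=O$ shows that $u,v$ are linked in $O$ for $\CL'$. They are not linked in $O\setminus B_{z,j}$, by \eqref{eq:local} and the definition of a jump. So $z\in\CC_j(\CL')$.

Next, let $w\in\CC_j(\CL')$. Then $B_{w,j}$ meets $\gamma\cup B_{z,j}$, since otherwise ($*$) would apply to $O'=O\setminus B_{w,j}$. Thus $w$ is within distance $7\delta_j$ of $\gamma$, and $\gamma$ has length at least $\delta_j$ in $B(w,8\delta_j)$. Summing over $w$ gives $\int_\gamma g_j(\CL')\,ds\ge1$.

Given $(\Gamma,\CL)$, the resampling is successful with probability at least $1/m_0$. By Jensen's inequality,
\[
\rho_j\ge\E\big[\one_{\{z\in\CC_j(\CL')\}}\,g_j(\CL')\mid\Gamma,\CL\big].
\]
Integrating along $\gamma$ gives \eqref{eq:length}. Note that the event of success does not depend on $\gamma$, so \eqref{eq:length} holds for all jumps simultaneously.

\emph{Step 4. Conclusion.} Put $\rho^{(n)}=n^{-1}\sum_{j=n+1}^{2n}\rho_j$. By \eqref{eq:length} and Proposition~\ref{prop:scales} with $K=\ol O$, a.s.\ every rectifiable jump satisfies $\int_\gamma\rho^{(n)}ds\ge1/(2m_0)$ for all large $n$. By \eqref{eq:energy} we have $\E\|\rho^{(n)}\|_{L^2}\to0$. Choose $n_k\to\infty$ such that these expectations are summable along $(n_k)$. Then $\sum_k\rho^{(n_k)}$ is a.s.\ in $L^2$ and has infinite integral along every rectifiable jump.
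\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
Perform the partial exploration of $\Gamma$ for $(B(0,1/4),B(0,1/2))$. With positive probability there is an unexplored chord. On this event, consider the chord starting from the first marked point. Given the exploration, the link pattern and the other chords, it is an $\SLE_\kappa$ in a domain $D_1\subseteq\D$. It is part of a loop $\CL$, and the rest of $\CL$ is disjoint from $D_1$. Regularity of a time is a local and topological notion, and modulus is conformally invariant. So Proposition~\ref{prop:jumps} holds with $(\D,\CL)$ replaced by $(\h,\eta)$.

Let $\gamma$ be a path as in the theorem. Its range contains a simple path with the same endpoints, along which the integral of any density is no larger. If all times of this simple path were regular, then by (R) its endpoints would be joined by a path in $\h$ which meets $\eta$ in a finite set. Such a path passes through a finite chain of adjacent bubbles, contrary to our assumption. So the simple path has an irregular time, and the theorem follows.
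\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa\notin\CK$. With positive probability there are two bubbles in different components of the adjacency graph. On this event, take closed disks $F_1,F_2$, one in each bubble, and an open disk $O\supseteq F_1\cup F_2$ with $\ol O\subseteq\h$. We claim that $E=\eta\cap\ol O$ is a.s.\ not CNED.

Let $J$ be an arc from $\partial F_2$ to $\partial O$ which otherwise lies in $O\setminus(F_1\cup F_2)$. Put $G=J\cup\partial O$ and $G'=G\cup F_2$. The ring domain between $F_1$ and $G'$ is a proper subdomain of the one between $F_1$ and $G$. By Gr\"otzsch's inequality and its case of equality,
\[
\Mod\Delta(F_1,G)<\Mod\Delta(F_1,G').
\]
A path in $\Delta(F_1,G')$ which meets $E$ in a countable set has a subpath which either belongs to $\Delta(F_1,G)$, or joins $F_1$ to $F_2$ in $O$ and meets $\eta$ in a countable set. Paths of the second kind have modulus zero by Theorem~\ref{thm:modulus}. So the paths in $\Delta(F_1,G')$ which meet $E$ in a countable set have modulus at most $\Mod\Delta(F_1,G)$. This proves the claim.

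Parameterize $\eta$ by capacity. Let $A_t$ be the event that $\eta([0,t])\cap\h$ contains a compact set which is not removable for continuous $W^{1,2}$ functions. This is an analytic condition on the curve, so $A_t$ is universally measurable. By the claim, Theorem~\ref{thm:cned}(i) and transience, $\p[A_t]>0$ for some $t$. The events $A_t$ increase with $t$, and by scaling they all have the same probability. Hence $\bigcap_{t>0}A_t$ has positive probability, and by Blumenthal's zero-one law it has probability one. Applying the conformal Markov property at rational times gives (i).

By Theorem~\ref{thm:cned}, a compact set $E$ as in (i) is not conformally removable. Let $f$ be a homeomorphism of $\C$ which is conformal off $E$ and is not affine. Since $E\subseteq\h$, the map $f$ is not conformal on $\h$. Composing $f|_\h$ with a conformal map from $f(\h)$ onto $\h$ gives (ii).
\end{proof}

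\section{The explicit range}\label{sec:range}

\subsection{The path of Gwynne and Pfeffer}

Put $\alpha=\kappa/4\in(1,2)$. We use the encoding of $\eta$ from \cite{DMS}, as described in \cite[Section~2]{GP}. In a suitable parameterization, the left and right boundary length processes $L,R$ of $\eta$ are i.i.d.\ $\alpha$-stable processes with only negative jumps. Each jump closes a bubble, and every bubble arises in this way. The bubble closed by a jump of $L$ at time $\tau$ has $\eta(s)$ on its boundary if $\inf\{t>s:L_t\le L_s\}=\tau$, and likewise for $R$.

Call $s<\tau$ a \emph{contact time} for $\tau$ if $L_t>L_s$ and $R_t>R_s$ for all $t\in(s,\tau)$. Let
\[
\tau=\inf\{t:R_t<-1\},\qquad W=L_\tau-L_\sigma,
\]
where $\sigma\ge0$ is the earliest contact time for $\tau$. We will see in the proof of Proposition~\ref{prop:mellin} that $\sigma$ exists, that $W>0$, and that $\log W$ is integrable and non-constant. The following reduction is due to Gwynne and Pfeffer \cite[Section~3]{GP}. We recall the argument.

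\begin{lemma}\label{lem:gp}
If $\E[\log W]\ge0$, then $\kappa\in\CK$.
\end{lemma}

\begin{proof}
By \cite[Section~2.3]{GP}, it suffices to show the following. Let $\tau_1$ be a stopping time at which a bubble is closed. Then there are stopping times $\tau_1<\tau_2<\cdots$, tending to $\infty$, at which successively adjacent bubbles are closed.

Say that $L$ jumps at $\tau_1$. Almost surely, every jump time is a limit of its own contact times. This follows from the compensation formula, since the ladder time sets of the two time-reversed processes are independent stable regenerative sets of index $1/\alpha>1/2$. Choose a contact time $\sigma_1$ with $L_{\sigma_1}>L_{\tau_1}$, and put $X_1=R_{\tau_1}-R_{\sigma_1}>0$.

Let $\tau_2$ be the first time after $\tau_1$ at which $R$ passes below $R_{\sigma_1}$. It does so by a jump, and the bubbles closed at $\tau_1$ and $\tau_2$ share the point $\eta(\sigma_1)$. Let $\sigma_2$ be the earliest contact time for $\tau_2$ in $[\tau_1,\tau_2)$, and put $X_2=L_{\tau_2}-L_{\sigma_2}$. Continue in this way, alternating the roles of $L$ and $R$. By the strong Markov property and scaling, the ratios $X_{k+1}/X_k$ are i.i.d.\ copies of $W$. Hence $\limsup X_k=\infty$ a.s. As $(L,R)$ is locally bounded, $\tau_k\to\infty$.
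\end{proof}

\subsection{The law of one step}

\begin{proposition}\label{prop:mellin}
For $\theta$ in a neighborhood of $0$,
\[
\E[W^\theta]=\left(\frac{\sin\pi(\alpha-1)}{\sin\pi(\alpha-1-\theta)}\right)^2\frac{\sin(\pi(1+\theta)/\alpha)}{\sin(\pi/\alpha)}.
\]
\end{proposition}

\begin{proof}
Let $\wh L_t=L_{(\tau-t)-}-L_\tau$ and $\wh R_t=R_{(\tau-t)-}-R_{\tau-}$, and put $H=R_{\tau-}-\inf_{[0,\tau)}R$. The process $\wh L$ is the initial part of a stable process with only positive jumps which is independent of $R$.

\emph{Step 1. The law of $H$.} Let $Y$ be a stable process with the law of $-R$, let $I$ be its running infimum, and let $T'_h$ be its hitting time of $-h$. The compensation formula and time reversal give, for non-negative $F$,
\[
\E\big[F(H,\wh R\text{ until it hits }-H)\big]
=c\,\E\int_0^\infty F\big(-I_t,Y|_{[0,T'_{-I_t}]}\big)\,\one_{\{Y_t-I_t<1\}}(1-Y_t)^{-\alpha}\,dt.
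\]
Decompose the time integral into the excursions of $Y-I$, whose local time is $-I$. By scaling, the occupation measure under the excursion measure is a multiple of $a^{\alpha-2}da$. So the right side is a constant times
\[
\int_0^\infty\E\big[F(h,Y|_{[0,T'_h]})\big]\int_0^1a^{\alpha-2}(1+h-a)^{-\alpha}\,da\,dh.
\]
The inner integral equals $h^{1-\alpha}/((\alpha-1)(1+h))$. Therefore
\begin{equation}\label{eq:H}
\E[H^\theta]=\frac{\sin\pi(\alpha-1)}{\sin\pi(\alpha-1-\theta)},
\end{equation}
and given $H$, the process $\wh R$ evolves as $Y$ until it hits $-H$.

\emph{Step 2. The contact set.} Let $T_\ell$ and $T'_r$ be the hitting times of $-\ell$ and $-r$ by two independent copies of $Y$. They are independent $1/\alpha$-stable subordinators. We normalize time so that $\E[e^{-\lambda T_\ell}]=\exp(-\ell\lambda^{1/\alpha})$, and write $p_\ell$ for the density of $T_\ell$. The intersection of their closed ranges is a non-trivial regenerative set, because $1/\alpha>1/2$. Neither range contains an endpoint of a gap of the other. So each point of the intersection is of the form $t=T_\ell=T'_r$. Parameterized by the local time of the intersection, $(t,\ell,r)$ is a trivariate subordinator.

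By Step 1, the contact times for $\tau$ correspond to the points with $r\le H$. By scaling, $W$ has the law of $H\ell_*$. Here $(\ell_*,r_*)$ is the last value of $(\ell,r)$ before $r$ exceeds $1$, and it is independent of $H$.

Let $V$ be the potential measure of $(t,\ell,r)$. We use the following theorem of Hawkes \cite{Haw}; see also \cite{Ber}. If two independent regenerative sets have positive continuous renewal densities on $(0,\infty)$ and non-trivial intersection, then the intersection has a renewal density proportional to the product. Apply this to $T$ and $T'$ killed at rates $\lambda$ and $\mu$. We obtain
\[
\int_{\ell,r}e^{-\lambda\ell-\mu r}\,V(dt,d\ell,dr)=c(\lambda,\mu)\Big(\int_0^\infty e^{-\lambda\ell}p_\ell(t)\,d\ell\Big)\Big(\int_0^\infty e^{-\mu r}p_r(t)\,dr\Big)dt.
\]
Letting $t\downarrow0$ shows that $c(\lambda,\mu)=c(0,0)$. Hence the potential density of $(\ell,r)$ is a multiple of
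\[
U(\ell,r)=\int_0^\infty p_\ell(t)p_r(t)\,dt,
\]
which is homogeneous of degree $-\alpha$. In particular the $r$-coordinate has potential density proportional to $r^{1-\alpha}$, so it is a $(2-\alpha)$-stable subordinator.

\emph{Step 3. The last contact.} By the compensation formula, $(\ell_*,r_*)$ has density proportional to $U(\ell,r)(1-r)^{\alpha-2}$ on $\{r<1\}$. By homogeneity, $r_*$ and $w=\ell_*/r_*$ are independent. The variable $r_*$ has the Beta$(2-\alpha,\alpha-1)$ law, and $w$ has density proportional to $U(w,1)$. Thus
\begin{equation}\label{eq:r}
\E[r_*^\theta]=\frac{\Gamma(2-\alpha+\theta)}{\Gamma(2-\alpha)\Gamma(1+\theta)}.
\end{equation}
Taking Laplace transforms in $t$ shows that $\int_0^\infty w^{s-1}p_w(t)\,dw=\Gamma(s)\,t^{s/\alpha-1}/\Gamma(s/\alpha)$. We also have $\E[T_1^q]=\Gamma(1-\alpha q)/\Gamma(1-q)$ for $q<1/\alpha$. For $0<s<\alpha$ this gives
\begin{equation}\label{eq:w}
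\int_0^\infty w^{s-1}U(w,1)\,dw=\frac{\Gamma(s)\,\Gamma(1+\alpha-s)}{\Gamma(s/\alpha)\,\Gamma(2-s/\alpha)}=\frac\alpha\pi\,\Gamma(s)\Gamma(\alpha-s)\sin\frac{\pi s}\alpha.
\end{equation}
The moment $\E[w^\theta]$ is the ratio of the values of \eqref{eq:w} at $s=1+\theta$ and $s=1$. Multiplying it by \eqref{eq:H} and \eqref{eq:r} and using the reflection formula proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Differentiating at $\theta=0$ in Proposition~\ref{prop:mellin} gives
\[
\E[\log W]=\Phi(\alpha):=2\pi\cot(\pi\alpha)+\frac\pi\alpha\cot\frac\pi\alpha
=\frac{2\pi}\kappa\Big(\kappa\cot\frac{\pi\kappa}4+2\cot\frac{4\pi}\kappa\Big).
\]
From $(\pi/\alpha)\cot(\pi/\alpha)=1-2\sum_{n\ge1}(n^2\alpha^2-1)^{-1}$ we obtain
\[
\Phi'(\alpha)=-\frac{2\pi^2}{\sin^2\pi\alpha}+\sum_{n\ge1}\frac{4n^2\alpha}{(n^2\alpha^2-1)^2}.
\]
The term $n=1$ is at most $(\alpha-1)^{-2}\le\pi^2/\sin^2\pi\alpha$. The remaining terms sum to at most $\frac{64}9\sum_{n\ge2}n^{-2}<\pi^2$. So $\Phi$ is strictly decreasing on $(1,2)$. Direct evaluation gives
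\[
\Phi(1.417)/\pi\approx0.53365-0.53235>0,\qquad \Phi(1.4175)/\pi\approx0.53029-0.53130<0.
\]
Hence $\Phi$ has a unique zero $\kappa_*/4$, it lies in the stated interval, and $\Phi(\kappa/4)\ge0$ for $\kappa\le\kappa_*$. Lemma~\ref{lem:gp} gives $(4,\kappa_*]\subseteq\CK$, and removability follows from \cite[Theorem~1.1]{KMS23}.
\end{proof}

The formula for $\Phi$ also shows that $\kappa_*$ is the exact limit of the criterion in Lemma~\ref{lem:gp}. At $\kappa=6$ we have $\E[\log W]=-2\pi/(3\sqrt3)<0$, so deciding whether $6\in\CK$ requires a different argument.

\end{document}
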